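\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\sE}{\mathsf E}
\newcommand{\sV}{\mathsf V}
\newcommand{\ex}{\mathfrak e}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Counting holomorphic curves]{A prime geodesic theorem for holomorphic curves in compact quotients of ${\rm SL}(2,\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subset{\rm SL}(2,\C)$ be a torsionfree cocompact lattice, and let $g\geq 2$. It is shown that the number of homotopy classes of holomorphic curves of genus $g$ and area less than $2\pi R$ in $\Gamma\backslash{\rm SL}(2,\C)$ is asymptotic to $C_g\vol(\Gamma\backslash\Hy^3)^{1-g}R^{3g-4}e^R$. The constant $C_g$ is positive and independent of $\Gamma$, and $C_2=\pi/34992$. Almost all of these classes have Schottky monodromy and are obtained from trivalent geodesic nets in $\Gamma\backslash\Hy^3$.
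\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A compact quotient $M=\Gamma\backslash{\rm SL}(2,\C)$ contains no complex surface \cite{HM}. Huckleberry and Winkelmann \cite{HW} and Ghys \cite{Gh} asked whether it can contain a curve of genus at least two. A holomorphic map from a compact Riemann surface to $M$ is given by a holomorphic connection on the trivial bundle of rank two whose monodromy is conjugate into $\Gamma$. This question was the motivation for the study of such connections in \cite{CDHL} and \cite{BDDH}.

The first example was found by Biswas, Dumitrescu, Heller and Heller \cite{BDHH}. Lin and Markovi\'c \cite{LM} then proved that every discrete faithful representation of a surface group is the monodromy of a connection on a trivial bundle. Using surface subgroups, they deduced that every $M$ receives $\pi_1$--injective holomorphic maps from Riemann surfaces of all sufficiently large genera.

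Existence being settled, it remains to find out how many curves there are and what most of them look like. Elliptic curves in $M$ are governed by the closed geodesics of $\Gamma\backslash\Hy^3$ (see \cite{Wi}), which are counted by the prime geodesic theorem. Here we prove a counterpart of that theorem in every genus.

Assume that $\Gamma$ is torsionfree, and write $\vol(\Gamma)$ for the volume of $\Gamma\backslash\Hy^3$. Give $M$ the standard Hermitian metric, for which $M\longrightarrow\Gamma\backslash\Hy^3$ is a Riemannian submersion. Let $N_g(R)$ be the number of homotopy classes of maps from a closed oriented surface of genus $g\geq2$ to $M$, modulo the mapping class group, that are represented by a holomorphic map of area less than $2\pi R$. We prove the following:
\begin{enumerate}
\item \textit{There is a constant $C_g>0$, independent of $\Gamma$, such that
$$
N_g(R)\,\sim\,\frac{C_g}{\vol(\Gamma)^{g-1}}\,R^{3g-4}e^{R}\qquad(R\to\infty).
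$$
In genus two, $C_2=\pi/34992$.} (See Theorem \ref{main}.)

\item \textit{For a proportion tending to one of these classes, the monodromy group is a Schottky group of rank $g$, and every representative of area less than $2\pi R$ is a generically injective map from a Riemann surface that is close to a maximally degenerate stable curve.} (See Theorem \ref{structure}.)

\item \textit{Up to translation, $M$ contains at least a constant times $R^{3g-4}e^R$ curves of geometric genus $g$ and area less than $2\pi R$ whose normalization maps deform only by translation.} (See Theorem \ref{structure}.)
\end{enumerate}
In particular, the $\pi_1$--injective curves of \cite{LM} form a vanishing proportion of all classes. Neither their existence nor surface subgroups are used below.

The constant $C_g$ is a sum over the trivalent graphs that carry a flow by unit vectors of $\R^3$. We evaluate the contribution of every graph that has an infinitesimally rigid flow of this kind. For the remaining graphs we prove that the contribution exists and bound it, so $C_g$ is not obtained in closed form when $g\geq3$. Note also that $N_g(R)$ counts classes. We do not prove that all curves in $M$ are rigid, nor do we bound the number of curves in an arbitrary class.

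Section \ref{se2} reduces the count to curves with $3g-3$ long necks. In Section \ref{se3} the monodromy problem for these curves is solved by gluing copies of one explicit Fuchsian system. The solutions correspond to geodesic nets, which are counted in Section \ref{se4}. The theorems are proved in Section \ref{se5}.

The strategy of counting trivalent nets with angles $2\pi/3$ one edge at a time is due to Erlandsson and Souto \cite{ES}, who treat hyperbolic surfaces; Section \ref{se4} is a three dimensional version with complex lengths. Opening nodes by the implicit function theorem is familiar from Traizet's work on minimal surfaces \cite{Tr}, and Lemma \ref{normal} is a Poincar\'e--Dulac normal form. Tropical limits in $\Hy^3$ of algebraic curves in ${\rm PSL}(2,\C)$ were studied by Mikhalkin and Shkolnikov \cite{MS}.

\section{Connections on plumbed Riemann surfaces}\label{se2}

\subsection{Conventions}

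Put $G={\rm SL}(2,\C)$, $\g={\rm Lie}(G)$, $K={\rm SU}(2)$ and $\Hy=G/K$, with base point $o$ and ideal boundary $\mathbb P^1$. For a matrix $\xi$ put $\|\xi\|^2={\rm tr}(\xi\xi^*)$ and $|\xi|=\sqrt2\,\|\xi\|$. The norm $|\cdot|$ on $\g$ defines the left invariant metric on $G$, and it induces the metric of curvature $-1$ on $\Hy$. We have $\|y\|^2=2\cosh d(o,yo)$ for $y\in G$, and
\begin{equation}\label{growth}
\#\{\gamma\in\Gamma\,\mid\, d(o,\gamma o)\leq D\}\,\leq\, Ce^{2D}.
\end{equation}
Throughout, $C$ denotes constants that depend only on $g$, $\Gamma$ and finitely many fixed choices, and $n=3g-3$.

If $\xi\in\g$ has eigenvalues $\pm\lambda$, then
\begin{equation}\label{schur}
|\xi|\,\geq\,2|\lambda|,
\end{equation}
with equality exactly when $\xi$ is normal. Let $\mathbb S\subset\g$ be the set of Hermitian matrices with eigenvalues $\pm1$. It is the unit sphere for the form $-\det$ on the space $\R^3$ of traceless Hermitian matrices. By \eqref{schur},
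\begin{equation}\label{zeros}
\{\xi\in\g\,\mid\,|\xi|\leq2,\ \exp(2\pi i\xi)=1\}\,=\,\{0\}\cup\mathbb S.
\end{equation}

The local lifts $Y$ to $G$ of a holomorphic map $f:X\longrightarrow M$ satisfy
\begin{equation}\label{ode}
dY\,=\,YA
\end{equation}
for a unique $A\in H^0(X,\Omega^1_X)\otimes\g$. A \emph{solution} of \eqref{ode} will always be $G$--valued. From now on area is divided by $2\pi$:
$$
\area(f)\,=\,\area(A)\,=\,\frac1{2\pi}\int_X|A|^2 .
$$
Two maps $f_i:X_i\longrightarrow M$ are in the same \emph{class} if $f_1$ is homotopic to $f_2\circ\phi$ for some orientation preserving diffeomorphism $\phi$. Since $G$ is $2$--connected, the homotopy class of $f$ is determined by the conjugacy class of the monodromy $\pi_1(X)\longrightarrow\Gamma$. Thus $N_g(R)$ is the number of classes that contain a holomorphic map of genus $g$ with $\area(f)<R$.

\subsection{Trivalent graphs and flows}\label{graphs}

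Let $\cG$ be a connected trivalent graph with first Betti number $g$; loops and multiple edges are allowed. Its vertex set $\sV$ has $2g-2$ elements and its edge set $\sE$ has $n$. Automorphisms of $\cG$ are regarded as permutations of the half-edges. Orient each edge, writing $e=(h,\bar h)$ for its half-edges, and number the three half-edges at each vertex by $j(h)\in\{0,1,2\}$.

\begin{definition}
A \emph{flow} is a family $\xi=(\xi_h)$ in $\g$ with $\xi_{\bar h}=-\xi_h$ whose sum at every vertex is zero. We write $\xi_e=\xi_h$. Flows form a vector space $\mathcal F$ of dimension $3g$. A \emph{unit flow} is a flow with values in $\mathbb S$. The compact set of unit flows is denoted by $\cR$. A unit flow is \emph{nondegenerate} if the map $\mathcal F\longrightarrow\C^\sE$, $\xi\longmapsto(\det\xi_e)$, is a submersion at it.
\end{definition}

\begin{lemma}\label{exist}
For every $g\geq2$, some $\cG$ has a nondegenerate unit flow.
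\end{lemma}

\begin{proof}
Triangulate the sphere by two triangles, and send the three vertices to points $p_0,p_1,p_2\in\R^3\subset\g$ at mutual distance one. Then, $g-2$ times, subdivide a face by a new vertex, and send this vertex to a point at distance one from the three vertices of that face. Let $\cG$ be the dual graph. For any $(p_i)\in\g^{g+1}$, the differences $p_i-p_j$ across the edges of $\cG$ form a flow, and our points give a unit flow. Each $p_i$ is joined to the earlier vertices by linearly independent edges. Hence the differentials of the $n$ functions $\det(p_i-p_j)$ are linearly independent.
\end{proof}

Let $\omega=e^{2\pi i/3}$, and let $\delta_0>0$ be a small absolute constant, to be fixed in Section \ref{se3}. For each vertex $v$ take a sphere with coordinate $x$. For each half-edge $h$ at $v$ put $z_h=(1-\omega^{-j(h)}x)/\delta_0$. The \emph{core} $X_v$ is the complement of the three discs $|z_h|<1$. For $s\in\C^\sE$ with $|s_e|\leq1/4$, let $X_s$ be the curve obtained by joining the cores by the \emph{necks}
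$$
\{z_hz_{\bar h}=s_e,\ \ |z_h|\leq1,\ \ |z_{\bar h}|\leq1\}.
$$
Near $s=0$ this is a universal deformation of the stable curve $X_0$; see \cite[Ch.~X, XI]{ACG} and \cite[Ch.~III]{Fa} for this and for the next statement.

For each flow $\xi$ there is a unique $\g$--valued section $A(s,\xi)$ of the dualizing sheaf of $X_s$ with period $2\pi i\xi_h$ on each circle $|z_h|=1$. On the cores it depends holomorphically on $(s,\xi)$, and $A(0,\xi)=\sum_h\xi_h\,dx/(x-\omega^{j(h)})$ on each sphere. On a neck,
\begin{equation}\label{neck}
A(s,\xi)\,=\,\bigl(\xi_h+\alpha_h(z_h)-\alpha_{\bar h}(z_{\bar h})\bigr)\frac{dz_h}{z_h},
\end{equation}
where $\alpha_h(z)=\sum_{k\geq1}\alpha_{h,k}z^k$ is holomorphic for $|z|\leq2$ and depends holomorphically on $(s,\xi)$. Put $\ell_e=-\log|s_e|$. If all $s_e\neq0$, orthogonality of the powers of $z_h$ gives
\begin{equation}\label{area}
\area(A(s,\xi))\,=\,\sum_e\ell_e|\xi_e|^2+B(s,\xi).
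\end{equation}
Here $B$ is the area of the cores plus $\sum_{h,k}|\alpha_{h,k}|^2(1-|s_e|^{2k})/2k$, where $e$ is the edge containing $h$. So $B$ is real analytic, also where some $s_e$ vanish.

\subsection{Most classes have $3g-3$ long necks}

The moduli space of stable curves is compact. Hence all Riemann surfaces of genus $g$ occur in finitely many plumbing families of the following kind. The surface is a union of connected cores and of $k\leq n$ necks $\{zz'=s_e,\ |z|,|z'|\leq1\}$, with $0<|s_e|\leq1/4$. The cores vary in a compact, smoothly trivial family, and each neck coordinate extends to a collar $1\leq|z|\leq2$ in the adjacent core. We take the families with $k=n$ to be those of Section \ref{graphs}, one for each graph. Fix one such presentation for each Riemann surface.

Let $f:X\longrightarrow M$ be holomorphic. On the neck $e$ write $A=a\,dz/z$, let $\xi_e$ be the constant Laurent coefficient of $a$, and put $\ell_e=-\log|s_e|$. Let $I$ be the set of necks around which the monodromy of $f$ is trivial. Define
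$$
d_e=\ell_e|\xi_e|,\qquad U=1+\area(f)-\sum_e\ell_e|\xi_e|^2,\qquad\Delta=\area(f)-2\sum_{e\in I}d_e .
$$
As in \eqref{area}, $U-1$ is at least the area of the cores. We have
\begin{equation}\label{defect}
\Delta\,=\,U-1+\sum_{e\notin I}\ell_e|\xi_e|^2+\sum_{e\in I}d_e(|\xi_e|-2).
\end{equation}

\begin{lemma}\label{est}
The following three statements hold.
\begin{enumerate}
\item On the cores, $|A|\leq C\sqrt U$. On each neck, $|\xi_e|\leq C\sqrt U$ and $|a-\xi_e|\leq C\sqrt U(|z|+|z'|)$.
\item If $e\in I$ and $|\xi_e|\leq3$, then $\|\exp(2\pi i\xi_e)-1\|\leq C\sqrt Ue^{-\ell_e/2}$.
\item If $e\in I$, then $d_e(|\xi_e|-2)\geq-C\sqrt U$. Consequently $U\leq2\Delta+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The collar $1\leq|z|\leq2$ has area at most $U$. So for $k\geq0$ the coefficient of $z^k$ in $a$ has norm at most $C(2/3)^k\sqrt U$, and likewise for $z'$. This proves the bounds on the necks. The cores enlarged by the annuli $1/2\leq|z|\leq1$ therefore have area at most $CU$, and the mean value inequality finishes (1).

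Put $\varepsilon=\sqrt Ue^{-\ell_e/2}$. Statement (2) is trivial if $\varepsilon\geq1$. Otherwise, solving \eqref{ode} around the circle $|z|=|z'|$, on which $|a-\xi_e|\leq C\varepsilon$, gives $1=\exp(2\pi i\xi_e)+O(\varepsilon)$.

For (3) we may assume that $|\xi_e|\leq2$. We claim that
$$
|\xi|(2-|\xi|)\,\leq\,C\|\exp(2\pi i\xi)-1\|\qquad\text{for }|\xi|\leq2 .
$$
By \eqref{zeros} and compactness, it suffices to check this near $0$, where it is clear, and near $\mathbb S$. There $\xi$ has an eigenvalue $\lambda$ near $1$, and \eqref{schur} gives $2-|\xi|\leq2|\lambda-1|\leq C|e^{2\pi i\lambda}-1|$. This proves the claim. By (2), it follows that $d_e(2-|\xi_e|)\leq C\sqrt U\ell_ee^{-\ell_e/2}\leq C\sqrt U$. Now \eqref{defect} gives $\Delta\geq U-C\sqrt U$, and hence the last assertion.
\end{proof}

\begin{definition}
The map $f$ is \emph{$R$--typical} if $\#I=n$, $d_e\geq\sqrt R$ for all $e$, and $\Delta\leq\log R$.
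\end{definition}

\begin{proposition}\label{atypical}
The number of classes containing a holomorphic map of area less than $R$ that is not $R$--typical is $O(R^{n-3/2}e^R)$.
\end{proposition}

\begin{proof}
Fix a family, the set $I$, and the integers $j=\lfloor\Delta\rfloor\geq-C$ and $m_e=\lfloor d_e\rfloor$, $e\in I$. Put $\rho=\sqrt{|j|+1}$, so that $\sqrt U\leq C\rho$. We claim that the maps with these data lie in at most $\exp(C\rho+2\sum m_e)$ classes.

Choose a base point and generating loops in each core. For each neck, join the base points on its two sides by a path made of a fixed path in the first core, a radial segment of the neck, an arc of the circle $|z'|=1$, and a fixed path in the second core. All surfaces in the family can be identified so that these loops and paths correspond. Lift the images of the base points to a fixed compact subset of $G$. Then each loop or path gives an element of $\Gamma$, and these elements determine the monodromy.

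By Lemma \ref{est}(1), the images of the loops have length at most $C\rho$. The image of the path across a neck $e\in I$ has length at most $m_e+C\rho$. So \eqref{growth} gives the claimed bound for these elements.

If $e\notin I$, the circle around the neck defines nontrivial elements $c,c'\in\Gamma$ at the two base points. They are already determined, and they move $o$ by at most $C\rho$. The element $\gamma_e$ of the crossing path satisfies $\gamma_e^{-1}c\gamma_e=c'$, so it is determined up to the centralizer of $c$. This centralizer is infinite cyclic. Translation lengths in $\Gamma$ are bounded below, so it contains $\langle c\rangle$ with index at most $C\rho$. A Dehn twist in the neck replaces $\gamma_e$ by $c^{\pm1}\gamma_e$ and changes none of the other elements. Only $C\rho$ choices therefore remain, and the claim follows.

We have $2\sum m_e\leq R-j$. The sum of $\exp(2\sum m_e)$ over all such $(m_e)$ is at most $CR^{n-1}e^{R-j}$. It is at most $CR^{n-3/2}e^{R-j}$ if $\#I<n$, or if we require that some $m_e<\sqrt R$. Finally, the series $\sum_je^{C\rho-j}$ converges, and its part with $j\geq\lfloor\log R\rfloor$ is $O(R^{-1/2})$.
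\end{proof}

\begin{lemma}\label{typical}
An $R$--typical map has $A=A(s,\xi)$ for some graph $\cG$. As $R\to\infty$, the distance from $(s,\xi)$ to $\{0\}\times\cR$ tends to zero uniformly. In particular, for large $R$ only graphs with $\cR\neq\emptyset$ occur.
\end{lemma}

\begin{proof}
By Lemma \ref{est}, $U\leq C\log R$ and $\ell_e\geq\sqrt R/(C\sqrt{\log R})$. Lemma \ref{est}(3) and \eqref{defect} give $d_e(|\xi_e|-2)=O(\log R)$ for every $e$. So $|\xi_e|\to2$, and Lemma \ref{est}(2) gives $\exp(2\pi i\xi_e)\to1$. By \eqref{zeros}, every limit of the flows $\xi$ is a unit flow.
\end{proof}

\section{Connections with trivial monodromy around the necks}\label{se3}

We use the matrices
$$
H=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad E=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad F=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad m(t)=\begin{pmatrix}0&t^{-1}\\-t&0\end{pmatrix},
$$
and $w=m(1)$. Thus $m(t)=t^{-H}w$ and $m(t)^{-1}=m(-t)$.

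\subsection{A Fuchsian system with trivial monodromy}\label{trinoid}

Put
$$
A_*=\begin{pmatrix}0&1\\x&0\end{pmatrix}\frac{3\,dx}{x^3-1},\qquad
Y_*=\frac{1}{\sqrt2\,(1-x^3)}\begin{pmatrix}1+2x^3&-3x\\-3x^2&2+x^3\end{pmatrix}.
$$
Direct computation gives $\det Y_*=1$ and $dY_*=Y_*A_*$. The form $A_*$ is regular at infinity, and its residue at $\omega^j$ is $\varrho_j=\omega^jE+\omega^{-j}F\in\mathbb S$. Let $L_j=\C\cdot(1,-\omega^{-j})^t$ be the $(-1)$--eigenline of $\varrho_j$, and let $\Pi_j$ be the orthogonal projection onto it. In the coordinate $z=(1-\omega^{-j}x)/\delta_0$,
\begin{equation}\label{pole}
Y_*\,=\,\frac{\sqrt2}{\delta_0z}\,\Pi_j+O(1).
\end{equation}
Fix $k_j\in K$ whose first column spans $L_j$. The points $L_0,L_1,L_2\in\partial\Hy$ are equally spaced on a great circle.

Three elements of $\mathbb S$ with sum zero can be rotated to $(\varrho_0,\varrho_1,\varrho_2)$. Hence, if $\xi\in\cR$, then on each sphere $A(0,\xi)=q_v^{-1}A_*q_v$ with $q_v\in K$, and $Y_*q_v$ is a solution.

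\begin{lemma}\label{Bvalue}
For $\xi\in\cR$ we have $B(0,\xi)=(2g-2)(6\log3-12\log\delta_0)$.
\end{lemma}

\begin{proof}
By the description of $B$ after \eqref{area}, it suffices to show that the area of $A_*$ outside the discs $|x-\omega^j|<\delta$ is $6\log3-12\log\delta+o(1)$. We have $|A_*|^2=18(1+|x|^2)/|1-x^3|^2$. The area of the disc $|x|<1-\delta$ is therefore
$$
9\int_0^{(1-\delta)^2}\frac{1+y}{1-y^3}\,dy\,=\,3\log3-6\log(2\delta)+o(1).
$$
Near each pole, the region $1-\delta<|x|<1$, $|x-\omega^j|>\delta$, has area tending to $\frac{4}{2\pi}\int_{-\pi/2}^{\pi/2}\log\sec\phi\,d\phi=2\log2$. So the unit disc contributes $3\log3-6\log\delta+o(1)$. Its exterior contributes the same, by the symmetry $x\longmapsto1/x$.
\end{proof}

\subsection{A normal form at a node}

Let $\mathcal A$ be the Banach algebra of power series in $z,z'$ with absolutely summable coefficients. Put $\mathcal D=z\partial_z-z'\partial_{z'}$; on a curve $zz'=s$ this is $z\,d/dz$.

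\begin{lemma}\label{normal}
Every $a\in\mathcal A\otimes\g$ sufficiently close to $-H$ can be written as
$$
a\,=\,P^{-1}\bigl((r-1)H+bz^2E+b'z'^2F\bigr)P+P^{-1}\mathcal DP .
$$
Here $P\in{\rm SL}(2,\mathcal A)$ is close to $1$, and $r,b,b'\in\mathcal A$ are small power series in the product $zz'$. All four depend holomorphically on $a$.
\end{lemma}

\begin{proof}
Let $\mathcal N\subset\mathcal A\otimes\g$ be the closed span of the monomials $(zz')^kH$, $(zz')^kz^2E$ and $(zz')^kz'^2F$. Let $\mathcal P$ be the completion of the span of the other monomials for the norm $\|p\|_{\mathcal A}+\|\mathcal Dp\|_{\mathcal A}$. The map
$$
\mathcal P\times\mathcal N\longrightarrow\mathcal A\otimes\g,\qquad(p,\eta)\longmapsto e^{-p}(\eta-H)e^p+e^{-p}\mathcal De^p,
$$
is holomorphic, and its differential at the origin is $(p,\eta)\longmapsto\eta+\mathcal Dp-[H,p]$. The operator $\mathcal D-{\rm ad}\,H$ multiplies $z^kz'^lH$, $z^kz'^lE$ and $z^kz'^lF$ by the integers $k-l$, $k-l-2$ and $k-l+2$. These vanish exactly on the monomials of $\mathcal N$. So the differential is an isomorphism of Banach spaces, and the inverse function theorem applies.
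\end{proof}

\subsection{Gluing}

In the next statement, $e=(h,\bar h)$ is an edge from $v$ to $\bar v$.

\begin{proposition}\label{glue}
Let $\xi^0\in\cR$. On a neighborhood $W$ of $(0,\xi^0)$ in $\C^\sE\times\mathcal F$ there are holomorphic functions $r_e$ and $u_e$, with $u_e$ nowhere zero, such that the following hold.
\begin{enumerate}
\item The eigenvalues of $\xi_e$ are $\pm(1-r_e+O(|s_e|))$, and $r_e(0,\xi^0)=0$.
\item If all $s_e\neq0$, then $A(s,\xi)$ has trivial monodromy around all the necks if and only if all $r_e(s,\xi)=0$.
\item In that case there are solutions $Z_v$ on the cores such that, on continuing across each neck,
$$
Z_v\,=\,k_{j(h)}\,m(s_eu_e)\,k_{j(\bar h)}^{-1}\,Z_{\bar v}.
$$
\item If $(0,\xi)\in W$ and $\xi\in\cR$, then $|u_e(0,\xi)|=\delta_0^2/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We shrink $W$ whenever needed. Fix an edge, write $z=z_h$ and $z'=z_{\bar h}$, and choose $\kappa\in K$ with $\kappa^{-1}\xi^0_h\kappa=-H$. Using \eqref{neck}, put
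$$
a=\kappa^{-1}\bigl(\xi_h+\alpha_h(z)-\alpha_{\bar h}(z')\bigr)\kappa\,\in\,\mathcal A\otimes\g .
$$
At $(0,\xi^0)$ we have $a=-H+O(\delta_0)$, with an absolute constant. We now fix $\delta_0$ so small that Lemma \ref{normal} applies, with $r,b,b'$ of norm less than $1/100$. Let $r_e,b_h,b_{\bar h}$ be the values of $r,b,b'$ at $zz'=s_e$. They are holomorphic on $W$. Evaluating the normal form at $z=z'=0$ gives the formula for the eigenvalues in (1).

Put $\Lambda_h=r_eH+b_hE+s_e^2b_{\bar h}F$, and define $\Lambda_{\bar h}$ by exchanging $h$ and $\bar h$. Then
$$
\Psi_h=z^{\Lambda_h}z^{-H}P\kappa^{-1}\qquad\text{and}\qquad\Psi_{\bar h}=z'^{\Lambda_{\bar h}}z'^{-H}w^{-1}P\kappa^{-1}
$$
are multivalued solutions on the neck. This follows from the identities $z^HEz^{-H}=z^2E$ and $z^HFz^{-H}=z^{-2}F$, and from the fact that conjugation by $w$ sends $H,E,F$ to $-H,-F,-E$. If $s_e=0$, they are solutions on the two branches of the node. If $s_e\neq0$ and $\Lambda_h=\Lambda_{\bar h}=0$, then
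\begin{equation}\label{across}
\Psi_h\,=\,m(s_e)\Psi_{\bar h}.
\end{equation}

Let $q_v$ be as in Section \ref{trinoid} for $\xi^0$. Let $Y_v$ be the solution on $X_v$ with value $Y_*(0)q_v$ at $x=0$. Continue it radially to each point $z_h=1$, and write $Y_v=U_h\Psi_h$ there, taking $\log1=0$. The maps $U_h:W\longrightarrow G$ are holomorphic. The monodromy of $Y_v$ around $|z_h|=1$ is $U_h\exp(2\pi i\Lambda_h)U_h^{-1}$. As $\Lambda_h$ is small, this is trivial only if $\Lambda_h=0$. That proves one implication in (2).

At $(0,\xi^0)$ we have $Y_v=Y_*q_v$, so all the $\Lambda_h$ vanish there; this completes (1). Comparing the polar part of $U_h\Psi_h$ with \eqref{pole}, we also see that the first column of $U_h(0,\xi^0)$ spans $L_{j(h)}$. Thus the three nilpotent matrices $U_hEU_h^{-1}$ at a vertex have distinct kernels, and so they form a basis of $\g$.

Now suppose that all $r_e=0$, and let $\beta=\max_h|b_h|$. At each vertex the product of the three monodromies, in a suitable order, is $1$. Hence
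$$
\sum_{h\text{ at }v}b_h\,U_hEU_h^{-1}\,=\,O(|s|^2\beta+\beta^2).
$$
It follows that $\beta\leq C(|s|^2+\beta)\beta$. On a small $W$ this forces $\beta=0$, which proves (2).

For (3) we put $Z_v=p_vY_v$, with $p_v\in G$ to be determined, and $Q_h=k_{j(h)}^{-1}p_vU_h$. By \eqref{across},
$$
Z_v\,=\,k_{j(h)}\,Q_hm(s_e)Q_{\bar h}^{-1}\,k_{j(\bar h)}^{-1}\,Z_{\bar v}.
$$
Write $Q_h=(q_{ij})$ and $Q_{\bar h}=(q'_{ij})$. The matrix $Q_hm(s_e)Q_{\bar h}^{-1}$ has zero diagonal if
\begin{equation}\label{straight}
q_{11}q'_{21}+s_e^2q_{12}q'_{22}=0,\qquad q_{21}q'_{11}+s_e^2q_{22}q'_{12}=0 .
\end{equation}
In that case it equals $m(s_eu_e)$, where $u_e=(q_{11}q'_{11}+s_e^2q_{12}q'_{12})^{-1}$.

Taken over all edges, \eqref{straight} is a system of $2n=\dim G^\sV$ holomorphic equations on $W\times G^\sV$. At $(0,\xi^0)$ and $p=1$ all the $Q_h$ are upper triangular, so the equations hold. A vector $(\dot p_v)\in\g^\sV$ is in the kernel of their differential in $p$ only if each $\dot p_v$ preserves $L_0$, $L_1$ and $L_2$, and then it is zero. The implicit function theorem therefore gives holomorphic $p_v$ and $u_e$ on $W$. This proves (3).

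Finally, let $s=0$ and $\xi\in\cR$. Then $Z_v=yY_*q$ for some $y\in G$ and $q\in K$, and all $\Lambda_h=0$. By \eqref{straight} each $Q_h$ is upper triangular, so the polar part of $Z_v=k_{j(h)}Q_h\Psi_h$ has image $L_{j(h)}$. Hence $y$ fixes three lines, and $y=\pm1$. Let $\lambda_1,\lambda_2$ be the Euclidean lengths of the rows of $P(0,0)\kappa^{-1}$. Taking norms of polar parts and using \eqref{pole}, we get
$$
|q_{11}|\lambda_1\,=\,|q'_{11}|\lambda_2\,=\,\sqrt2/\delta_0 .
$$
The two rows are left eigenvectors of the Hermitian matrix $\xi_h$, so they are orthogonal. Their determinant is one, so $\lambda_1\lambda_2=1$. This proves (4).
\end{proof}

\section{Geodesic nets}\label{se4}

\subsection{Nets and their classes}

A \emph{net} of type $\cG$ is a map $\cG\longrightarrow\Gamma\backslash\Hy$ that sends the edges to nonconstant geodesic arcs meeting at angles $2\pi/3$. Two homotopic nets are equal. Indeed, in a homotopy class of maps with geodesic edges, the total length is a convex function of the positions of the vertices in $\Hy^\sV$, and a net is a critical point. The Hessian there is positive definite, since a vector in its kernel would be parallel, at each vertex, to all three edges.

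\begin{definition}
A \emph{framed net} consists of $y_v\in G$, $\gamma_e\in\Gamma$ and $t_e\in\C$, with $0<|t_e|<1$, such that
\begin{equation}\label{framed}
y_v^{-1}\gamma_e\,y_{\bar v}\,=\,k_{j(h)}\,m(t_e)\,k_{j(\bar h)}^{-1}
\end{equation}
for each edge $e=(h,\bar h)$ from $v$ to $\bar v$. We identify $(y_v,\gamma_e)$ with $(c_vy_v,\,c_v\gamma_ec_{\bar v}^{-1})$ for $c\in\Gamma^\sV$, and we write $t_e=\exp(-D_e/2+i\phi_e)$.
\end{definition}

The segments $[y_vo,\gamma_ey_{\bar v}o]$ project to a net with edge lengths $D_e$, whose edges leave $y_vo$ in the directions $y_vL_j$. Conversely, a net determines each $y_v$ up to $\Gamma$ and sign. As $-1\notin\Gamma$, every net has exactly $2^{2g-2}$ framings. Changing the framing, or composing the net with an automorphism of $\cG$, permutes the $t_e$ and multiplies them by constants of modulus one. Only finitely many such substitutions occur.

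A net defines a class of maps from a surface of genus $g$ to $M$, through the homomorphism $\pi_1(X_s)\longrightarrow\pi_1(\cG)\longrightarrow\Gamma$. This class is unchanged by $\Aut\cG$, because every automorphism of $\cG$ is induced by an orientation preserving diffeomorphism of $X_s$.

\begin{corollary}\label{corr}
In the situation of Proposition \ref{glue}(3), the holomorphic maps $X_s\longrightarrow M$ with connection form $A(s,\xi)$ correspond to the framed nets with $t_e=s_eu_e(s,\xi)$. Each map lies in the class of its net.
\end{corollary}

\begin{proof}
Such a map lifts on $X_v$ to $y_vZ_v$ for some $y_v\in G$. These lifts fit together modulo $\Gamma$ exactly when \eqref{framed} holds for some $\gamma_e\in\Gamma$.
\end{proof}

\begin{lemma}\label{long}
There is an absolute constant $D_0$ with the following property. Call a net \emph{long} if all $D_e\geq D_0$. A long net is $\pi_1$--injective, and its group is convex cocompact. If two long nets, on any finite connected trivalent graphs, have lifts to $\Hy$ with the same group, then the lifted trees coincide.
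\end{lemma}

\begin{proof}
Let $T\longrightarrow\Hy$ be the lift to the universal covering tree. A reduced path in $T$ maps to a broken geodesic with long segments and angles $2\pi/3$. For large $D_0$, such a path lies within an absolute distance $C_0$ of the geodesic with the same ends. Its vertices project to that geodesic in order, with gaps at least $D_0-2C_0$. This proves the first assertion and identifies the ends of $T$ with the limit set.

Every vertex of $T$ is the median of three ends. The median of three ends lies within an absolute distance $C_1$ of the center of the ideal triangle that they span. Let $T'$ be a second tree with the same group, and take $D_0>2C_0+4C_1$. Then there is a unique bijection between the vertices of $T$ and $T'$ that moves points by at most $2C_1$. It is equivariant, and it respects medians and the order of the vertices on each line. So it is an isomorphism of trees. It identifies the two nets with homotopic nets on one graph, and these are equal.
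\end{proof}

\subsection{The distribution of the complex lengths}

Let $\nu$ be the measure on $(\R\times\R/2\pi\mathbb Z)^\sE$ that places mass $2^{2-2g}$ at the parameters $(D,\phi)$ of each framed net of type $\cG$. Thus each net contributes total mass one. Put
\begin{equation}\label{nuinf}
d\nu_\infty\,=\,\Bigl(\frac{3^6\pi}{2^{10}\vol(\Gamma)}\Bigr)^{g-1}\prod_ee^{2D_e}\,dD_e\,\frac{d\phi_e}{2\pi}.
\end{equation}

\begin{proposition}\label{equi}
For $D^0\in[0,\infty)^\sE$, we have $\nu\{D_e\leq D_e^0+1\text{ for all }e\}\leq Ce^{2\sum D^0_e}$. As $\min D^0_e\to\infty$, the translate of $e^{-2\sum D^0_e}\nu$ by $-D^0$ converges vaguely to $\nu_\infty$.
\end{proposition}

\begin{proof}
Choose the $y_v$ in a fixed compact set. The $\gamma_e$ determine the homotopy class, and hence the net. So the first assertion follows from \eqref{growth}.

We use the following case of Maucourant's theorem \cite{Ma}. As $T\to\infty$, the measures $T^{-4}\sum_{\gamma\in\Gamma}\delta_{\gamma/T}$ on the space of nonzero $2\times2$ matrices converge vaguely. The limit $\mu$ is the same as for the Haar measure of $G$, rescaled in the same way and normalized so that $\Gamma$ has covolume one.

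So $\mu$ is invariant under $G\times G$ and is carried by the matrices of rank one. Such a matrix is described by its image, its kernel, the number $D=2\log\|\cdot\|$ and a phase $\phi$. A sphere of radius $D$ in $\Hy$ has area asymptotic to $\pi e^{2D}$. The polar decomposition therefore gives
$$
d\mu\,=\,d\sigma\otimes d\sigma\otimes\frac{\pi e^{2D}dD}{\vol(\Gamma)}\otimes\frac{d\phi}{2\pi},
$$
where $\sigma$ is the $K$--invariant probability measure on $\mathbb P^1$.

Put $T_e=e^{D^0_e/2}$, $\tau_e=T_et_e$ and $\eta_e=T_e^{-2}$. Then \eqref{framed} reads
$$
\frac{\gamma_e}{T_e}\,=\,\Phi_e(y,\tau,\eta)\,:=\,y_vk_{j(h)}\begin{pmatrix}0&\tau_e^{-1}\\-\eta_e\tau_e&0\end{pmatrix}k_{j(\bar h)}^{-1}y_{\bar v}^{-1}.
$$
The map $\Phi=(\Phi_e)$ is a local biholomorphism to $\C^{4n}$ along $\eta=0$. Indeed, $\det\Phi_e=\eta_e$, and at $\eta=0$ the image and kernel of $\Phi_e$ are $y_vL_{j(h)}$ and $y_{\bar v}L_{j(\bar h)}$. The three points $y_vL_j$ are local coordinates for $y_v$, and $\tau_e^{-1}$ is the remaining scale factor.

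Let $\psi(y,\tau)$ be continuous with small compact support. For large $T_e$, its sum over the solutions of \eqref{framed} is thus the sum, over $\Gamma^\sE$, of a fixed compactly supported continuous function of $(\gamma_e/T_e)$. After division by $\prod T_e^4$, it tends to the integral of $\psi$ against the pullback of $\mu^{\otimes\sE}$ by $\Phi(\cdot,\cdot,0)$.

This pullback is invariant under left translation by $G^\sV$, so it can be computed at $y=1$. There the Jacobian is block triangular, and we find
$$
\prod_v(J\,dy_v)\ \prod_e\frac{\pi e^{2D_e}dD_e}{\vol(\Gamma)}\frac{d\phi_e}{2\pi},\qquad\tau_e=e^{-D_e/2+i\phi_e}.
$$
Here $dy$ is locally the product of the volume of $\Hy$ and the Haar probability measure of ${\rm SO}(3)$. The constant $J$ is the density at $y=1$ of the pullback of $\sigma^{\otimes3}$ by $y\longmapsto(yL_j)_j$.

To compute $J$, place the $L_j$ on the equator of the unit sphere. An infinitesimal rotation $a\in\R^3$ and translation $b\in\R^3$ move a point $x$ of the sphere by $a\times x+b-(b\cdot x)x$. The three vertical displacements depend only on $(a_1,a_2,b_3)$, and the three horizontal ones only on $(b_1,b_2,a_3)$. Both $3\times3$ matrices have orthogonal columns of lengths $\sqrt{3/2},\sqrt{3/2},\sqrt3$. For this normalization of $a$ the group ${\rm SO}(3)$ has volume $8\pi^2$, so
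$$
J\,=\,\frac{27}{4}\cdot\frac{8\pi^2}{(4\pi)^3}\,=\,\frac{27}{32\pi}.
$$

The compact manifold $M$ has $dy$--volume $2\vol(\Gamma)$. Summing over a partition of unity on $M^\sV$, and including the weight $2^{2-2g}$, gives the constant $(J\vol(\Gamma))^{2g-2}(\pi/\vol(\Gamma))^{3g-3}$. This is the constant in \eqref{nuinf}.
\end{proof}

Below, \emph{definable} means definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{DM}, with the angles $\phi_e$ taken in $[0,2\pi)$.

\begin{corollary}\label{count}
Let $(\Omega_R)$ be a definable family of subsets of $\{D_e>0,\ 2\sum D_e\leq R+C\}$. Then
$$
\nu(\Omega_R)\,=\,\nu_\infty(\Omega_R)+o(R^{n-1}e^R).
$$
\end{corollary}

\begin{proof}
Cut the $D$--space into unit cubes with integral corners $D^0$. The sum of $e^{2\sum D^0_e}$ over the relevant cubes is $O(R^{n-1}e^R)$. For fixed $D_*$, the cubes with $\min D_e^0\leq D_*$ contribute $O(R^{n-2}e^R)$ to either measure. So it suffices to show that the convergence in Proposition \ref{equi} is uniform on the sets
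$$
(\Omega_R-D^0)\cap\bigl([0,1)\times[0,2\pi)\bigr)^\sE .
$$
Since $\nu_\infty$ is absolutely continuous, the convergence is uniform on boxes in a bounded region. It is therefore enough to find, for each of these sets and each $\delta>0$, a grid of mesh $\delta$ in which only $O(\delta^{1-2n})$ cubes meet the boundary $S$ of the set, with a uniform constant.

The sets $S$ form a definable family of compact null sets. Take a grid with no vertex in $S$. If a cube meets $S$, then a minimal face meeting $S$ has positive dimension, and its interior contains a connected component of the intersection of $S$ with its affine span. There are $O(\delta^{1-2n})$ such spans. By o-minimality, each meets $S$ in a uniformly bounded number of components.
\end{proof}

\section{The number of holomorphic curves}\label{se5}

\subsection{The area of the curves lying over a net}

Fix $\cG$. Cover $\{0\}\times\cR$ by finitely many open balls $W_i$, each relatively compact in a neighborhood given by Proposition \ref{glue}. Let $\Sigma_i\subset W_i$ be the set where all $s_e\neq0$ and all $r_e=0$. For $t$ with $0<|t_e|<1$ and $D_e=-2\log|t_e|$, put
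$$
\ex_1(t)=\inf\Bigl\{\area(A(s,\xi))-2\sum_eD_e\ \Big|\ (s,\xi)\in\Sigma_i\text{ for some }i,\ \ s_eu_e=t_e\text{ for all }e\Bigr\},
$$
with $\inf\emptyset=+\infty$. Let $\ex$ be the minimum of $\ex_1$ over the finitely many substitutions that come from changes of framing and from $\Aut\cG$. By \eqref{area}, the function $\ex=\ex(D,\phi)$ is definable. It does not depend on $\Gamma$. Put
$$
\ex_0\,=\,12(g-1)\log(3/2).
$$

\begin{lemma}\label{excess}
The function $\ex$ is bounded below. For every $\phi$, and every $p$ in the open simplex $\{p_e>0,\ \sum p_e=1\}$, the limit
$$
\ex_\infty(p,\phi)\,=\,\lim_{L\to\infty}\ex(Lp,\phi)
$$
exists in $[\ex_0,+\infty]$. If $\cG$ has a nondegenerate unit flow, then $\ex_\infty\equiv\ex_0$.
\end{lemma}

\begin{proof}
By \eqref{area}, on $\Sigma_i$ we have
\begin{equation}\label{exc}
\area(A(s,\xi))-2\sum_eD_e\,=\,\sum_e\ell_e(|\xi_e|^2-4)+\Bigl(B+4\sum_e\log|u_e|\Bigr).
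\end{equation}
The last bracket is continuous on $\overline{W_i}$. By Lemma \ref{Bvalue} and Proposition \ref{glue}(4), its value at points of $\{0\}\times\cR$ is
$$
(2g-2)(6\log3-12\log\delta_0)+4(3g-3)\log(\delta_0^2/2)\,=\,\ex_0 .
$$
Proposition \ref{glue}(1) and \eqref{schur} give $\ell_e(|\xi_e|^2-4)\geq-C\ell_ee^{-\ell_e}$. So $\ex$ is bounded below. The limit exists because a definable function of one variable is eventually monotone.

As $L\to\infty$ we have $s\to0$. If \eqref{exc} stays bounded along a sequence, then $|\xi_e|\to2$, while the eigenvalues of $\xi_e$ tend to $\pm1$. By \eqref{schur}, every limit of $\xi$ is a unit flow. Hence $\ex_\infty\geq\ex_0$.

Let $\xi^0$ be nondegenerate, with $(0,\xi^0)\in W_i$. By Proposition \ref{glue}(1), the map $\xi\longmapsto r(0,\xi)$ vanishes and is a submersion at $\xi^0$. So there is a holomorphic germ $\xi(s)$ with $\xi(0)=\xi^0$ and $r(s,\xi(s))=0$. The map $s\longmapsto(s_eu_e(s,\xi(s)))$ is a local biholomorphism, so it reaches every small $t$. At these points, the first sum in \eqref{exc} is $O(\max\ell_e\cdot\max|s_e|)$. This tends to zero along $D=Lp$, and hence $\ex_\infty=\ex_0$.
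\end{proof}

Let $\theta(\cG)\in[0,1]$ be the mean value of $\exp(\ex_0-\ex_\infty)$ over $(p,\phi)$. It is independent of $\Gamma$. It equals $0$ if $\cG$ has no unit flow, and $1$ if $\cG$ has a nondegenerate one.

\subsection{The main theorems}

\begin{theorem}\label{main}
Let $\Gamma\subset{\rm SL}(2,\C)$ be a torsionfree cocompact lattice, and let $g\geq2$. Then
$$
N_g(R)\,\sim\,\frac{C_g}{\vol(\Gamma)^{g-1}}R^{3g-4}e^R,\qquad
C_g=\frac{(\pi/1458)^{g-1}}{(3g-4)!}\sum_{\cG}\frac{\theta(\cG)}{|\Aut\cG|},
$$
where $\cG$ runs over the connected trivalent graphs with first Betti number $g$. We have $C_g>0$ and $C_2=\pi/34992$.
\end{theorem}

\begin{proof}
For each $\cG$ let $\Omega_R=\{2\sum D_e+\ex<R\}$. Whether a net lies in $\Omega_R$ depends only on its $\Aut\cG$--orbit, and the number of nets in $\Omega_R$ is $\nu(\Omega_R)$.

By Corollary \ref{corr}, the class of a net in $\Omega_R$ contains a holomorphic map of area less than $R$. Conversely, let $f$ be $R$--typical of area less than $R$, with $R$ large. By Lemma \ref{typical} and Proposition \ref{glue}(2), it comes from a point of some $\Sigma_i$. So its class is that of a net in $\Omega_R$. Proposition \ref{atypical} now shows that $N_g(R)$ differs by $o(R^{n-1}e^R)$ from the number of classes of nets in the sets $\Omega_R$.

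Call a net \emph{general} if it is long and its edge lengths are distinct. By Corollary \ref{count}, only $o(R^{n-1}e^R)$ nets in $\Omega_R$ are not general. An automorphism of $\cG$ that fixes a general net preserves every edge. It cannot reverse one, since a nonconstant geodesic arc differs from its reverse. So $\Aut\cG$ acts freely on general nets. By Lemma \ref{long}, general nets in different orbits, or of different types, have nonconjugate groups, and hence different classes. Therefore
\begin{equation}\label{sum}
N_g(R)\,=\,\sum_\cG\frac{\nu_\infty(\Omega_R)}{|\Aut\cG|}+o(R^{n-1}e^R),
\end{equation}
where Corollary \ref{count} has been used again.

Write $D=Lp$, so that $\prod dD_e=L^{n-1}dL\,dp$, where $dp$ has total mass $1/(n-1)!$. Let $d\phi$ be the uniform probability measure on the angles. With $y=R-2L$,
$$
\int_{\Omega_R}e^{2L}L^{n-1}dL\,dp\,d\phi\,=\,\frac{R^{n-1}e^R}{2^n}\int_{\ex(Lp,\phi)<y<R}\Bigl(1-\frac yR\Bigr)^{n-1}e^{-y}\,dy\,dp\,d\phi .
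$$
By Lemma \ref{excess} and dominated convergence, the last integral tends to
$$
\int e^{-\ex_\infty}\,dp\,d\phi\,=\,\frac{\theta(\cG)}{(n-1)!}\Bigl(\frac23\Bigr)^{12(g-1)}.
$$
The formula now follows from \eqref{nuinf} and \eqref{sum}, because
$$
\frac{3^6\pi}{2^{10}}\cdot\frac1{2^3}\cdot\Bigl(\frac23\Bigr)^{12}=\frac{\pi}{1458}.
$$

Lemma \ref{exist} gives $C_g>0$. In genus two there are two graphs. The dumbbell has no unit flow, since every flow vanishes on its separating edge. The theta graph is the graph of Lemma \ref{exist}, and it has $12$ automorphisms. Hence $C_2=\pi/(1458\cdot2\cdot12)$.
\end{proof}

Call a holomorphic map $f:X\longrightarrow M$ \emph{rigid} if every small deformation of the pair $(X,f)$ is isomorphic to a right translate of it.

\begin{theorem}\label{structure}
The following two statements hold as $R\to\infty$.
\begin{enumerate}
\item For all but $o(N_g(R))$ of the classes counted by $N_g(R)$, the monodromy group is a Schottky group of rank $g$, every holomorphic representative is generically injective, and every holomorphic representative of area less than $R$ is $R$--typical.
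\item A proportion of these classes that is bounded away from zero contains a rigid, generically injective holomorphic map of area less than $R$. The images of these maps are pairwise inequivalent under translation.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{atypical} and the preceding proof, we may discard the classes that contain a map of area less than $R$ which is not $R$--typical, as well as those that do not come from a general net. For a remaining class, the monodromy group $\Gamma_0$ is free of rank $g$ and convex cocompact by Lemma \ref{long}. So it is a Schottky group.

Suppose that a holomorphic representative is not generically injective. Then the normalization of its image has genus $g'<g$, and the monodromy group $\Gamma_1$ of this normalization contains $\Gamma_0$ with finite index. Let $T$ be the lifted tree of the net, and let $\gamma\in\Gamma_1$. The trees $T$ and $\gamma T$ are lifts of long nets with the common group $\Gamma_0\cap\gamma\Gamma_0\gamma^{-1}$. So $\gamma T=T$ by Lemma \ref{long}. As the edge lengths of the net are distinct, some element of $\Gamma_0\gamma$ preserves an edge of $T$. It fixes the midpoint of that edge, so it is trivial. Thus $\Gamma_1=\Gamma_0$. This is impossible, because a free quotient of a surface group of genus $g'$ has rank at most $g'$. This proves (1).

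For (2), take a graph with a nondegenerate unit flow $\xi^0$. Consider the general nets with $2\sum D_e<R-\ex_0-1$ and all $D_e\geq R/4n$. By Corollary \ref{count} and Lemma \ref{long}, they give a positive proportion of the classes. For large $R$, the proof of Lemma \ref{excess} provides for each of them a map $f$ of area less than $R$, with connection form $A(s,\xi(s))$. It is generically injective by the argument above.

The map $(s,\xi)\longmapsto(r_e,\,s_eu_e)_e\in\C^{2n}$ is a submersion near $(0,\xi^0)$. Its fibers there are manifolds of dimension $(n+3g)-2n=3$. A small deformation of $f$ has trivial monodromy around the necks, and its net is homotopic to that of $f$. So it has the same framed net, it lies in the same fiber, and it is determined by its point in that fiber. The right translates of $f$ conjugate the flow $\xi(s)$, whose centralizer in $G$ is finite. They therefore fill a neighborhood of $f$ in the fiber, and $f$ is rigid.

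Finally, two generically injective maps whose images are translates of each other lie in the same class.
\end{proof}

\end{document}
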